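\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem*{propI}{Proposition I}
\newtheorem*{propII}{Proposition II}
\newtheorem*{propIII}{Proposition III}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fL}{\mathfrak L}
\newcommand{\tG}{\widetilde G}
\newcommand{\bW}{\overline W}
\begin{document}
\title[Prescribed Galois groups and minimal ramification]
{Maximal unramified $p$-extensions with prescribed Galois groups
over fields with minimal ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
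\maketitle

\section{Introduction}

Fix a prime number $p$. Every algebraic extension $F$ of $\Q$ has a
maximal unramified $p$-extension $L_p(F)$, and one would like to know
which pro-$p$-groups have the form $\tG_F(p)=\Gal(L_p(F)/F)$. For $F$ of
finite degree, Golod and Shafarevich \cite{GS} showed that this group can
be infinite, and Yahagi \cite{Yah} showed that its abelianization can be
any finite abelian $p$-group. Ozaki \cite{Oza} then proved that every
finite $p$-group occurs for some $F$ of finite degree, and that every
countably generated pro-$p$-group occurs for some algebraic extension $F$.

Later work has asked how small $F$ can be. Hajir, Maire and Ramakrishna
\cite{HMR} realize a finite $p$-group $G$ by a tame extension $F$ of any
number field $k_0$ with class number prime to $p$. Their extension $F/k_0$
is ramified at no more than $2+2\log_p\#G$ primes, or $1+3\log_p\#G$
primes if $\mu_p\subseteq k_0$. Maire and Sankara \cite{MS} added
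splitting conditions, and Kim \cite{Kim} lowered the degree of $F$ by
using the Frattini series of $G$. In these constructions each step takes
new ramified primes from the Chebotarev density theorem, so the number of
ramified primes grows with $G$.

Here we study the minimal number of ramified primes. We shall show that it
is at most three for all $p$ and all $G$, and that for certain $p$ it is
one. Write $q_p(x)=(x^{p-1}-1)/p \bmod p$ for the Fermat quotient of
$x\in\Z_p^\times$.

\begin{thm}\label{thm1}
For each prime $p$ there is a set $\Sigma_p$ of at most three prime
numbers such that every finite $p$-group $G$ is isomorphic to $\tG_F(p)$
for some number field $F$ of finite degree whose discriminant has no prime
factor outside $\Sigma_p$. One may take
\begin{enumerate}
\item[(i)] $\Sigma_p=\{2,p,\ell\}$, for infinitely many primes $\ell$, in
all cases;
\item[(ii)] $\Sigma_p=\{p,\ell\}$, for infinitely many primes $\ell$, if
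$p\not\equiv1\pmod 4$, or if $p$ is regular and not a Fermat prime;
\item[(iii)] $\Sigma_p=\{p\}$, if $p=4a^3+27$ with $a\in\Z$ and
\begin{equation}\label{fermat}
81\,(4q_p(2)-9q_p(3))\not\equiv2\pmod p .
\end{equation}
This holds for example for $p=23,\ 31,\ 59,\ 283$.
\end{enumerate}
If $p\ge5$ and $G\ne1$, then in each case $F$ can be chosen with root
discriminant at most $c\,p^{2f(G)}(\log\#G)^4$, where $f(G)$ is the length
of the Frattini series of $G$ and $c$ is independent of $G$.
\end{thm}

Thus every finite $23$-group is the $23$-class field tower group of a
field of discriminant $\pm23^m$. By Minkowski's theorem, (iii) is best
possible. The same sets serve for fields of infinite degree:

\begin{thm}\label{thm2}
Let $\Sigma_p$ be as in Theorem \ref{thm1}. Every countably generated
pro-$p$-group is isomorphic to $\tG_F(p)$ for some algebraic extension
$F/\Q$ in which no prime number outside $\Sigma_p$ ramifies.
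\end{thm}

Ozaki's construction proceeds by $p$-extensions from an imaginary
quadratic field in which $p$ does not split and whose class number is
prime to $p$. In that setting we can find the exact minimum, and it is
two:

\begin{thm}\label{thm3}
Let $K$ be $\Q(\mu_4)$ if $p=2$, $\Q(\mu_3)$ if $p=3$, and any imaginary
quadratic field with one prime above $p$ and class number prime to $p$ if
$p\ge5$. Let $\fp$ be the prime of $K$ above $p$. For infinitely many
primes $\fl$ of $K$, every finite $p$-group is isomorphic to $\tG_F(p)$
for some finite extension $F/K$ inside the maximal $p$-extension of $K$
unramified outside $\{\fp,\fl\}$. With any single prime in place of
$\{\fp,\fl\}$, only the trivial group occurs.
\end{thm}

The statement one would most like is that $\Sigma_p=\{p\}$ works for every
$p$. We have not proved this, nor that two primes suffice for every
$p\equiv1\pmod4$. Proposition III below reduces either statement, for a
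given $p$, to finding a single field that passes a finite test. Our fields
are totally imaginary and wildly ramified, so our results do not contain
the tameness, the signatures or the degree bounds of \cite{HMR} and
\cite{Kim}.

The proof does not use Ozaki's theorem. The Chebotarev density theorem is
applied at most once, before $G$ is given. After that, the freedom needed
at each step comes from the characters ramified at $p$.

\section{Strategy of construction}

We begin with notation. All homomorphisms of profinite groups are
continuous, and generation is meant topologically. For a totally imaginary
algebraic extension $E$ of $\Q$, let $\Omega(E)$ be its maximal
$p$-extension unramified outside $p$, and put
\[
\G_E=\Gal(\Omega(E)/E),\qquad C(E)=\Hom(\G_E,\F_p).
\]
For a prime $v\mid p$ of $E$, let $E_v$ be the union of the completions at
$v$ of the subfields of finite degree, and put
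$W_v=\Hom(\Gal(\overline{E_v}/E_v),\F_p)$. We write $z_v\in W_v$ for the
restriction of $z\in C(E)$.

If $E$ has finite degree, we write $h_E$ for its class number, put
$V(E)=\OO_E[1/p]^\times\otimes\F_p$, and identify $W_v$ with
$\Hom(E_v^\times,\F_p)$. When $p\nmid h_E$, class field theory gives
\begin{equation}\label{cft}
C(E)\simeq\Bigl\{(z_v)\in\bigoplus_{v\mid p}W_v\ \Bigm|\
\sum_v z_v(x)=0\ \text{ for all }x\in V(E)\Bigr\}.
\end{equation}

We call a totally imaginary number field $K$ of finite degree a
\emph{base field} if it has only one prime $\fp$ above $p$, if
$p\nmid h_K$, and if $\G_K$ is a free pro-$p$-group of rank $r_2(K)+1$.
The last condition says that $K$ is $p$-rational. The following are
well-known examples (see \cite[Chapter IV, \S3]{Gra}):
\begin{itemize}
\item $\Q(\mu_4)$ for $p=2$, and every imaginary subfield of $\Q(\mu_p)$
for an odd regular prime $p$;
\item for $p\ge5$, every imaginary quadratic field with one prime above
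$p$ and class number prime to $p$. This includes $\Q(\sqrt{-p})$, whose
class number is less than $p$ by Dirichlet's formula.
\end{itemize}

We shall often use the following standard remark. Suppose $p\nmid h_K$,
and consider the maximal $p$-extension of $K$ unramified outside one
prime. An inertia group at that prime lies in no subgroup of index $p$, so
it is the whole Galois group. Hence the prime is totally ramified, and
$L_p(F)=F$ for every intermediate field $F$. This proves the last
assertion of Theorem \ref{thm3}. It also applies to $\Omega(K)/K$ when $K$
is a base field.

Let $K$ be a base field, $K_\infty/K$ a $\Z_p$-extension with layers
$K_n$, and $k/K$ a finite extension. Put $k_n=kK_n$ for
$0\le n\le\infty$. We say that $(k,K_\infty)$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $s:=[k:K]\ge3$, and $\fp$ splits completely in $k$;
\item[(A2)] $p\nmid h_{k_1}$;
\item[(A3)] every $z\in C(k)$ with $z_v\in C(K)$ for all $v\mid p$ is the
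restriction of an element of $C(K)$.
\end{enumerate}
In (A3) we use $k_v=K_\fp$ to regard $C(K)$ as a subspace of each $W_v$.
We shall prove three propositions.

\begin{propI}
Let $K$ be a base field. Assume that $\mu_p\not\subseteq K_\fp$, or that
$(p,K)$ is $(2,\Q(\mu_4))$ or $(3,\Q(\mu_3))$. Then for infinitely many
primes $\fl$ of $K$ there is an admissible pair $(k,K_\infty)$ such that
$k/K$ is a cyclic $p$-extension unramified outside $\fl$.
\end{propI}

\begin{propII}
Let $p=4a^3+27$ be a prime satisfying \eqref{fermat}. Let $k$ be the
splitting field of $X^3+aX+1$, and let $K=\Q(\sqrt{-p})$. Then
$(k,K_\infty)$ is admissible for some $K_\infty$.
\end{propII}

\begin{propIII}
Let $(k,K_\infty)$ be admissible, and let $G$ be a countably generated
pro-$p$-group.
\begin{enumerate}
\item[(i)] There is a Galois extension $F/k_\infty$ inside $\Omega(k)$
with $\Gal(F/k_\infty)\simeq G^s$ and $\tG_F(p)\simeq G$.
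\item[(ii)] If $G$ is finite, the same holds with $k_n$ in place of
$k_\infty$ for all large $n$.
\item[(iii)] If $G$ is finite and $\mu_p\not\subseteq K_\fp$, one may take
any $n$ with $p^n\ge s\,((s+1)\log_p\#G+2)^2$ in (ii).
\end{enumerate}
\end{propIII}

The theorems follow from these. Propositions I and III give Theorem
\ref{thm3}. They also give cases (i) and (ii) of Theorems \ref{thm1} and
\ref{thm2}, with $\ell$ the prime number below $\fl$. For this we take
$K=\Q(\mu_4)$ if $p=2$ and $K=\Q(\sqrt{-p})$ if $p$ is odd. If
$p\equiv1\pmod4$ is regular and not a Fermat prime, we may take instead
the imaginary subfield of $\Q(\mu_p)$ of $2$-power degree. This is a
proper subfield, so $\mu_p\not\subseteq K_\fp$. Case (iii) follows from
Propositions II and III, because $X^3+aX+1$ has discriminant $-p$. The
four examples are checked in Section 4.

For the root discriminant, let $p\ge5$ and take the least $n$ allowed in
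Proposition III (iii), so that $p^n=O((\log\#G)^2)$. A local unit
congruent to $1$ modulo $p^2$ is a $p$-th power. By the
conductor-discriminant formula, an elementary abelian $p$-extension
unramified outside $p$ therefore multiplies the root discriminant by at
most $p^2$. Since $F/k$ is a tower of $n+f(G)$ such extensions, the bound
of Theorem \ref{thm1} follows.

\section{Proof of Proposition I}

Let $\fl$ be a prime of $K$ whose norm is $1$ modulo $p$. For a finite
extension $E/K$ inside $\Omega(K)$, put
\[
R(E)=\bigoplus_{\fL\mid\fl}(\OO_E/\fL)^\times\otimes\F_p .
\]
Part (i) of the next lemma is a familiar criterion, which is also used in
\cite{HMR}.

\begin{lem}\label{cyclic}
Let $k/K$ be a cyclic $p$-extension of degree at least $3$, unramified
outside $\fl$, in which $\fp$ splits completely. Let $M/K$ be the maximal
elementary abelian subextension of $\Omega(K)/K$.
\begin{enumerate}
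\item[(i)] If $\OO_{K_1}^\times\to R(K_1)$ has cokernel of dimension at
most one, then (A2) holds.
\item[(ii)] If $V(M)\to R(M)$ has cokernel of dimension at most one, then
(A3) holds.
\end{enumerate}
\end{lem}

\begin{proof}
Recall that $h_{K_1}$ and $h_M$ are prime to $p$. The cokernel in (i) is
the Frattini quotient of the Galois group of the maximal $p$-extension of
$K_1$ unramified outside $\fl$. That extension is therefore cyclic. A
prime which ramifies in its first layer is totally ramified, so the
intermediate field $k_1$ has no non-trivial unramified $p$-extension.

For (ii), apply the same argument to the maximal $p$-extension of $M$
which is unramified outside $\fl$ and completely split above $p$. It shows
that $kM$ has no non-trivial unramified $p$-extension completely split
above $p$. If $z\in C(k)$ has $z_v\in C(K)$ for all $v\mid p$, then its
restriction to $kM$ is locally trivial above $p$, and hence trivial. So
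$z$ is a character of $\Gal(kM/k)\simeq\Gal(M/K)$.
\end{proof}

\noindent{\bf The case $\mu_p\not\subseteq K_\fp$.}
Here $p\ge3$. Let $K_\infty$ be the cyclotomic $\Z_p$-extension and put
$r=r_2(K)$. Choose $M'\subseteq M$ with $M'K_1=M$ and
$\Gamma:=\Gal(M'/K)\simeq(\Z/p)^r$.

For $K\subseteq E\subseteq M$ we have $p\nmid h_E$. So $V(E)$ consists of
the classes in $E^\times\otimes\F_p$ whose valuations away from $p$ are
divisible by $p$. As $\mu_p\not\subseteq M$, we have
$(M^\times\otimes\F_p)^{\Gal(M/E)}=E^\times\otimes\F_p$, and therefore
$V(M)^{\Gal(M/E)}=V(E)$. The unit theorem gives $\dim V(E)=r[E:K]$. A
module over $\F_p[\Gal(M/K)]$ whose invariants have dimension $r$ embeds
in the free module of rank $r$. Comparing dimensions, we see that $V(M)$
is free of rank $r$. Consequently $V(M')\simeq\F_p[\Gamma]^r$, and the
norm maps $V(M)\to V(M')\to V(K)$ are surjective.

The augmentation ideal $I$ of $\F_p[\Gamma]$ has $r$ generators, so there
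is a $\Gamma$-homomorphism $f:V(M')\to\F_p[\Gamma]$ with image $I$. We
realize $f$ as a residue map. This device is due to Ozaki
\cite[Lemma 3]{Oza}, and our choice of $f$ is the one in the stability
theorem of \cite{HMR}.

Write $f(x)=\sum_{g\in\Gamma}\varphi(g^{-1}x)g$ with
$\varphi:V(M')\to\F_p\simeq\mu_p$. By Kummer theory, $\varphi$ is an
element of the Galois group of $M'(\mu_p,\sqrt[p]{V(M')})$ over
$M'(\mu_p)$. This extension is linearly disjoint from $M(\mu_p)$. Indeed,
$\Gal(M'(\mu_p)/M')\ne1$ acts on its Galois group by the cyclotomic
character, and acts trivially on $\Gal(M(\mu_p)/M'(\mu_p))$. By the
Chebotarev density theorem, infinitely many primes of $M'(\mu_p)$ of
absolute degree one have Frobenius $\varphi$ and are inert in $M(\mu_p)$.
Let $\fl\ne\fp$ be the prime of $K$ below one of them. Then $\fl$ has norm
$1$ modulo $p$, splits completely in $M'$ and is inert in $K_1$. Under an
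isomorphism $R(M')\simeq\F_p[\Gamma]$, the map $V(M')\to R(M')$ is $f$.

The norm element of $\F_p[\Gamma]$ annihilates $I$, so $V(K)\to R(K)$ is
zero. By class field theory there is a cyclic extension $k/K$ of degree
$p$, unramified outside $\fl$, in which $\fp$ splits. This gives (A1).
Since $\dim R(K_1)=1$, Lemma \ref{cyclic} (i) gives (A2). The primes above
$\fl$ are inert in $M/M'$, so the norm $R(M)\to R(M')$ is an isomorphism.
As $V(M)\to V(M')$ is surjective, the cokernel of $V(M)\to R(M)$ is
$\F_p[\Gamma]/I\simeq\F_p$. Lemma \ref{cyclic} (ii) gives (A3).

\medskip
\noindent{\bf The case $K=\Q(\mu_s)$ with $(p,s)=(2,4)$ or $(3,3)$.}
Here $\G_K$ is free on two generators $x,y$. Put $\pi=1-\zeta_s$,
$\pi_1=\sqrt[p]{\pi}$ and $K_1=K(\pi_1)$. By freeness, $K_1$ is the first
layer of a $\Z_p$-extension $K_\infty$. Let $\Phi$ denote the Frattini
subgroup, and let $\fl\ne\fp$ be any of the infinitely many primes whose
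Frobenius class in $\G_K/\Phi(\Phi(\G_K))$ contains the commutator
$[x,y]$.

The extension $K(\sqrt[s]{\OO_K[1/p]^\times})/K$ lies in $\Omega(K)$ and
is abelian of exponent dividing $p^2$, so $\fl$ splits completely in it.
Thus all $p$-units of $K$ are $s$-th powers modulo $\fl$. Hence there is a
cyclic extension $k/K$ of degree $s$, unramified outside $\fl$, in which
$\fp$ splits completely.

Let $E$ be $K_1$ or $M$. Then $\fl$ splits completely in $E$, and
$V(E)\simeq\Hom(\G_E,\mu_p)$. The rank of $V(E)\to R(E)$ is the dimension
of the subspace of $\G_E/\Phi(\G_E)$ spanned by the Frobenius elements
above $\fl$. These elements are the conjugates of $[x,y]$, so the subspace
is the image of $[\G_K,\G_K]$. It has codimension two, because
$\G_E/[\G_K,\G_K]\simeq\Z_p^2$. As $\G_E$ is free of rank $[E:K]+1$, the
map $V(E)\to R(E)$ has rank $[E:K]-1$, and its cokernel has dimension one.
For $E=M$ this gives (A3).

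For (A2) it is enough to show that $\OO_{K_1}^\times$ and $V(K_1)$ have
the same image in $R(K_1)$. The space $V(K_1)$ is generated by the units
and $\pi_1$. If $p=2$, then $\pi$ is a fourth power and $-1$ is a square
modulo $\fl$, so $\pi_1$ maps to zero. If $p=3$, then
$R(K_1)\simeq\F_3[\Gal(K_1/K)]$, and the image of $V(K_1)$ is the
augmentation ideal $I$. The image of $\pi_1$ is Galois invariant, because
$\zeta_3$ is a cube modulo $\fl$. It therefore lies in $I^2$, and the
units map onto $I$ by Nakayama's lemma. This proves Proposition I.
\hfill$\Box$

\section{Proof of Proposition II}

We first give a test that applies to any complex cubic field.

\begin{lem}\label{cubic}
Let $p\ge5$. Let $B$ be a complex cubic field, $k$ its Galois closure and
$K$ the quadratic subfield of $k$. Assume that $p\nmid h_Bh_K$, that $K$
has only one prime $\fp$ above $p$, and that $\fp$ splits completely in
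$k$. Let $\iota_0:B\to\Q_p$ and $\iota_1,\iota_2:B\to K_\fp$ be the three
embeddings. If $\iota_1$ maps $V(B)$ onto $K_\fp^\times\otimes\F_p$, then
$(k,K_\infty)$ is admissible for some $K_\infty$.
\end{lem}

\begin{proof}
The field $K$ is a base field. Decomposing the $p$-class group of $k$
under $\Gal(k/\Q)\simeq S_3$ shows that $p\nmid h_k$. Put
$Q=K_\fp^\times/p^{\Z}K_\fp^{\times p}$, written additively. Since $V(K)$
is generated by $p$, \eqref{cft} gives $C(K)=\Hom(Q,\F_p)$.

The space $Q$ is the sum of the two characters of $\Gal(K_\fp/\Q_p)$.
Hence $Q^3=\bigoplus_{v\mid p}k_v^\times/p^\Z k_v^{\times p}$ is the
regular representation of $S_3$. Its subspace $Y$ of triples with sum zero
consists of two copies of the two-dimensional irreducible representation.
A $p$-unit $x$ of $B$ has image $(\iota_0x,\iota_1x,\iota_2x)$, which lies
in the plane $Y^{\Gal(k/B)}$. By assumption these images span that plane,
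and the plane generates $Y$ as an $S_3$-module. So the image of $V(k)$
contains $Y$. A triple in $C(K)^3$ which annihilates $Y$ is constant, and
(A3) follows from \eqref{cft}.

Let $\varepsilon$ be a fundamental unit of $B$. Both $V(B)$ and
$K_\fp^\times\otimes\F_p$ have dimension three, so $\iota_1\varepsilon\ne0$
in $Q$. Choose an eigenvector $c\in C(K)$ for $\Gal(K/\Q)$ with
$b:=c(\iota_1\varepsilon)\ne0$, and a $\Z_p$-extension $K_\infty$ whose
first layer is cut out by $c$. The vector $(c(\iota_j\varepsilon))_j$ is
$(0,b,-b)$ or $(-2b,b,b)$, and in either case its cyclic shifts span a
plane. Hence the units of $k$ that are norms from $k_1$ have index
divisible by $p^2$ in $\OO_k^\times$. Exactly three primes ramify in
$k_1/k$. By Chevalley's formula the number of ambiguous ideal classes of
$k_1/k$ is prime to $p$, so $p\nmid h_{k_1}$.
\end{proof}

Now let $p=4a^3+27$, so that $p\ge23$, and let $B=\Q(\theta)$ with
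$\theta^3+a\theta+1=0$. This is a cubic field of discriminant $-p$. Its
Minkowski bound is $m=8\sqrt p/(9\pi)$, and so
$h_B\le m(1+\log m)^2\le4m^2<p$.

Put $u=1+a\theta$. Then $(u-1)^3+a^3u=0$. Hence $u$ is a unit of norm $1$,
the element $4-u$ has norm $p$, and
\begin{equation}\label{u}
(4-u)(2u+1)^2=pu .
\end{equation}
This equation has one root $u_0\equiv4\pmod p$ in $\Z_p$. Its other two
roots are conjugate, and lie in a ramified quadratic extension of $\Q_p$,
which must be $K_\fp$. In particular $\fp$ splits completely in $k$. Write
one of these two roots as $u_1=-\frac12+\varpi$. By \eqref{u}, $\varpi$ is
a uniformizer of $K_\fp$. By Lemma \ref{cubic}, it suffices to show that
the local units $u_1$ and $4-u_1$ are independent modulo $p$-th powers.

Define homomorphisms $\delta,\nu$ from the units of $K_\fp$ to $\F_p$ by
\[
x\equiv x_0(1+\delta(x)\varpi)\pmod{\varpi^2}\quad(x_0\in\Z),\qquad
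\nu(x)=q_p(N_{K_\fp/\Q_p}x).
\]
Then $\delta(u_1)=-2$ and $\delta(4-u_1)=-2/9$. So the two units are
independent if $\nu(u_1)\ne9\nu(4-u_1)$. Their norms to $\Q_p$ are $1/u_0$
and $p/(4-u_0)=(2u_0+1)^2/u_0$. From \eqref{u} we get
\[
u_0\equiv4\Bigl(1-\frac p{81}\Bigr),\qquad
2u_0+1\equiv9\Bigl(1-\frac{8p}{729}\Bigr)\pmod{p^2}.
\]
Since $q_p$ is a homomorphism and $q_p(1-bp)=b$, we find
\[
\nu(u_1)-9\nu(4-u_1)=8q_p(u_0)-18q_p(2u_0+1)
=16q_p(2)-36q_p(3)-\frac8{81}.
\]
This is non-zero by \eqref{fermat}, and Proposition II follows.
\hfill$\Box$

\medskip
The examples in Theorem \ref{thm1} (iii) are given by the following table.
\[
\begin{array}{c|cccc}
p&23&31&59&283\\ \hline
a&-1&1&2&4\\
q_p(2)&17&6&8&58\\
q_p(3)&17&17&41&242\\
81(4q_p(2)-9q_p(3))\bmod p&15&29&20&5
\end{array}
\]

Lemma \ref{cubic} can also supply sets of two primes for individual $p$
not covered by Theorem \ref{thm1} (ii). For $p=5$, take $B=\Q(\theta)$
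with $\theta^3=\theta+1$, of discriminant $-23$. The element $2-\theta$
has norm $5$. In the quadratic completion at $5$ we have
$\theta^2\equiv3\theta-8$, $\theta^{24}\equiv1+15\theta$ and
$(2-\theta)^{24}\equiv21+10\theta$ modulo $25$. So the lemma applies, and
one may take $\Sigma_5=\{5,23\}$.

\section{Preliminary results on the characters ramified at $p$}

The proof of Proposition III occupies the remaining three sections. From
now on $(k,K_\infty)$ is admissible. Let $S$ be the set of the $s$ primes
of $k$ above $p$. They are totally ramified in $k_\infty$, and we use the
same letters for the primes of $k_n$ above them.

For $0\le n\le\infty$, the spaces $W_v$ of $k_n$ are all identified with
the space $W_\fp$ of $K_n$, which we call $W^{(n)}$. Let $R$ be the kernel
of the surjection $\Gal(\overline{K_\fp}/K_\fp)\to\G_K$. Then $C(K_n)$ is
the subspace of $W^{(n)}$ consisting of the characters trivial on $R$. Put
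\[
\bW^{(n)}=W^{(n)}/C(K_n).
\]
Restriction to $R$ embeds this quotient in $\Hom(R,\F_p)$. So the maps
$\bW^{(n)}\to\bW^{(n')}$ are injective for $n\le n'$.

\begin{lem}\label{ascent}
For every $n$, the kernel of $C(k_n)\to\bigoplus_{v\in S}\bW^{(n)}$ is
$C(K_n)$.
\end{lem}

\begin{proof}
Since $\fp$ splits completely in $k$ and is totally ramified in
$\Omega(K)$, we have $\Gal(k\Omega(K)/k)\simeq\G_K$. Let $L$ be the
maximal unramified $p$-extension of $k\Omega(K)$ in which the primes above
$p$ split completely. It is Galois over $k$, and the kernel in question is
$\Hom(\Gal(L/k_n),\F_p)$. By (A3), the surjection $\Gal(L/k)\to\G_K$
induces an isomorphism on Frattini quotients. It has a section because
$\G_K$ is free, and this section must be surjective. Hence $L=k\Omega(K)$.
\end{proof}

Let $\K$ denote $k_\infty$. When $\mu_p\not\subseteq K_\fp$, we also allow
$\K=k_n$ with $n$ finite. Put $\G=\G_\K$ and $C=C(\K)$. Let $\bW$ be the
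corresponding space $\bW^{(n)}$, and write $w\mapsto\overline w$ for the
projections $W_v\to\bW$. For $v\in S$, fix a decomposition group
$D_v\subseteq\G$, with inertia subgroup $I_v$. For $T\subseteq S$, put
\[
C_T=\{c\in C\mid c_v=0\text{ for all }v\in S\setminus T\}.
\]

\begin{prop}\label{prop1}
The following hold.
\begin{enumerate}
\item[(a)] $\G$ is a free pro-$p$-group, and it is generated by the
conjugates of the $I_v$.
\item[(b)] For each $v\in S$ the map $C\to W_v$ is surjective. In
particular $W_v=\Hom(D_v,\F_p)$.
\item[(c)] If $\#(S\setminus T)\le1$, then the image of $C_T$ in $\bW^T$
is exactly the space of vectors with sum zero.
\item[(d)] $\dim\bW\ge p^n$ if $\K=k_n$, and $\dim\bW=\infty$ if
$\K=k_\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By (A2) and total ramification, $h_k$ and $h_{k_1}$ are prime to $p$.
Fukuda's theorem \cite{Fuk} states that if every ramified prime of a
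$\Z_p$-extension is totally ramified, and the layers $0$ and $1$ have the
same $p$-class number, then so do all layers. Thus $p\nmid h_{k_n}$ for
all finite $n$. This gives the second half of (a).

Let $n$ be finite, and put $r=r_2(K)p^n$. Let $\delta$ be $1$ if
$\mu_p\subseteq K_\fp$ and $0$ otherwise. Schreier's formula and the
structure of local fields give
\[
\dim C(K_n)=r+1,\qquad \dim W^{(n)}=2r+1+\delta,\qquad
\dim\bW^{(n)}=r+\delta .
\]
This proves (d). If $z\in C(k_n)$, then $\sum_vz_v$ annihilates $V(K_n)$,
so it lies in $C(K_n)$ by \eqref{cft}. Together with Lemma \ref{ascent},
this gives an exact sequence
\begin{equation}\label{seq}
0\longrightarrow C(K_n)\longrightarrow C(k_n)\longrightarrow
\Bigl\{(w_v)\in(\bW^{(n)})^S\Bigm|\sum_vw_v=0\Bigr\}.
\end{equation}
On the other hand $\dim V(k_n)\le sr+s-1+\delta$, so \eqref{cft} gives
\[
\dim C(k_n)\ge s(2r+1+\delta)-(sr+s-1+\delta)=(r+1)+(s-1)(r+\delta).
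\]
By \eqref{seq}, equality must hold. It follows that the last map of
\eqref{seq} is surjective, and that
$V(k_n)\to\bigoplus_vk_{n,v}^\times\otimes\F_p$ is injective.

The surjectivity is (c) for $T=S$. If $\overline c_v=0$, we can subtract
an element of $C(K_n)$ from $c$ to make $c_v=0$. This gives (c) for
$T=S\setminus\{v\}$. The image of $C(k_n)$ in $W_v$ contains $C(K_n)$ and
maps onto $\bW^{(n)}$, which gives (b). Both statements pass to the direct
limit over $n$.

The injectivity, together with $p\nmid h_{k_n}$, says that an element of
$k_n^\times$ is a $p$-th power if it generates the $p$-th power of an
ideal and is a local $p$-th power at every $v\in S$. By
\cite[Theorem 11.3]{Koc}, this implies that
\[
H^2(\G_{k_n},\F_p)\longrightarrow\bigoplus_{v\in S}H^2(k_{n,v},\F_p)
\]
is injective. If $\delta=0$, the groups on the right vanish. If
$\delta=1$, they are the $p$-torsion of the local Brauer groups, and
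restriction to $k_{n+1,v}$ kills them. In both cases $H^2(\G,\F_p)=0$, so
$\G$ is free.
\end{proof}

\section{The crucial proposition}

Let $\rho:\G\to\Gamma$ be a homomorphism to a finite $p$-group, with
kernel $N$. We call $\rho$ \emph{good} if:
\begin{enumerate}
\item[(G1)] for each $v_0\in S$, the groups $\rho(D_v)$ with $v\ne v_0$
generate $\Gamma$;
\item[(G2)] $N$ is generated by the $\G$-conjugates of the groups
$N\cap I_v$, $v\in S$.
\end{enumerate}
A good homomorphism is surjective by (G1). Condition (G2) says that the
fixed field $E$ of $N$ satisfies $L_p(E)=E$. The map to the trivial group
is good by Proposition \ref{prop1} (a).

Consider an extension of finite $p$-groups
\[
1\longrightarrow\Z/p\longrightarrow\Gamma'\longrightarrow\Gamma
\longrightarrow1 .
\]
Its kernel is central. So if $\rho':\G\to\Gamma'$ lifts $\rho$ and
$c\in C$, the product $c\rho'$ is again a lift of $\rho$. We shall show
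that a sufficiently general twist of this kind is good. The use of
decomposition groups to exclude central unramified extensions comes from
the theory of central class fields \cite{Fro83}, as it does in \cite{Oza}.

\begin{prop}\label{prop2}
Let $\rho$ be good, put $t=\log_p\#\Gamma$, and assume
$\dim\bW\ge s(t+2)^2$. Let $T\subseteq S$ with $\#(S\setminus T)\le1$. Let
$\rho':\G\to\Gamma'$ be a lift of $\rho$ such that $\rho'(N\cap I_v)=1$
for $v\in S\setminus T$. Then $c\rho'$ is good for some $c\in C_T$.
\end{prop}

\begin{proof}
Note that $\#T\ge2$. Put $J_v=N\cap I_v$ and $C^+=\Hom(N,\F_p)^\Gamma$.
The restriction $\psi_0=\rho'|_N$ lies in $C^+$.

\emph{Choice of $c$.} The cokernel of $C\to C^+$ embeds in
$H^2(\Gamma,\F_p)$. That space has dimension at most $t(t+1)/2$, as a
power-commutator presentation of $\Gamma$ shows. So there is a subspace
$Y_0\ni\psi_0$ of $C^+$ with
\[
C^+=Y_0+C|_N,\qquad \dim Y_0\le t(t+1)/2+1 .
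\]
Let $P_v$ be the space of $w\in W_v$ whose restriction to $J_v$ is the
restriction of an element of $Y_0$. The group $D_v/J_v$ has at most $t+1$
generators, because $I_v/J_v$ embeds in $\Gamma$ and $D_v/I_v$ is
procyclic. Hence $\dim P_v\le\dim Y_0+t+1$. Let $P\subseteq\bW$ be the sum
of the images of the $P_v$ for $v\in S$. Then
\[
\dim P+s\le s\bigl(t(t+1)/2+t+3\bigr)\le\dim\bW .
\]
Choose $\#T-1$ vectors of $\bW$ that are linearly independent modulo $P$,
and adjoin the negative of their sum. By Proposition \ref{prop1} (c),
these are the vectors $\overline c_v$ $(v\in T)$ for some $c\in C_T$. Thus
for $(a_v)\in\F_p^T$ we have
\begin{equation}\label{generic}
\sum_{v\in T}a_v\overline c_v\in P\quad\Longrightarrow\quad
\text{all the $a_v$ are equal.}
\end{equation}

Put $\psi=(c\rho')|_N=\psi_0+c|_N\in C^+$. Then
\begin{equation}\label{support}
\psi|_{J_v}\ne0\quad(v\in T),\qquad \psi|_{J_v}=0\quad(v\in S\setminus T).
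\end{equation}
The second assertion holds by assumption and because $c\in C_T$. If the
first failed at $v$, we would have $c_v\in P_v$, contrary to
\eqref{generic}.

\emph{Condition (G1).} Let $v_0\in S$. The groups $c\rho'(D_v)$ with
$v\ne v_0$ generate a subgroup of $\Gamma'$ that maps onto $\Gamma$. This
subgroup contains $\Z/p$, by \eqref{support} applied to some
$v\in T\setminus\{v_0\}$. So it is $\Gamma'$.

\emph{Condition (G2).} The kernel of $c\rho'$ is $N'=\ker\psi$. Let $N''$
be the closed normal subgroup of $\G$ generated by the groups
$N'\cap I_v$. We must show that $N''=N'$. Consider the $\Gamma$-module
$Y=\Hom(N/N'',\F_p)$. It contains $\psi$. Each $y\in Y$ vanishes on
$\ker(\psi|_{J_v})$, so $y|_{J_v}$ is a multiple of $\psi|_{J_v}$ for
every $v$.

We claim that $Y=\F_p\psi$. Suppose not. The $p$-group $\Gamma$ has a
non-zero fixed vector in $Y/\F_p\psi$. So there are
$y\in Y\setminus\F_p\psi$ and $\chi\in\Hom(\Gamma,\F_p)$ with
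\[
gy-y=\chi(g)\psi\qquad(g\in\Gamma).
\]
Write $y|_{J_v}=a_v\psi|_{J_v}$, taking $a_v=0$ for $v\notin T$. The group
$D_v$ normalizes $J_v$ and fixes $\psi|_{J_v}$, so it fixes $y|_{J_v}$. By
\eqref{support}, $\chi$ therefore vanishes on $\rho(D_v)$ for every
$v\in T$. Since $\rho$ satisfies (G1), we get $\chi=0$, that is,
$y\in C^+$.

Write $y=y_0+b|_N$ with $y_0\in Y_0$ and $b\in C$. For every $v\in S$, the
character $a_vc_v-b_v$ agrees with $y_0-a_v\psi_0$ on $J_v$, so it lies in
$P_v$. We have $\sum_{v\in S}\overline b_v=0$ by Proposition \ref{prop1}
(c). Summing over $v$, we obtain $\sum_{v\in T}a_v\overline c_v\in P$. By
\eqref{generic}, the $a_v$ with $v\in T$ have a common value $a$. Then
$y-a\psi$ is $\Gamma$-invariant and vanishes on every $J_v$. Since $\rho$
satisfies (G2), we get $y=a\psi$. This contradiction proves the claim.

It follows that $N/N''$ is procyclic. It is generated by the images of the
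conjugates of the $J_v$, and these images have order at most $p$. So
$N/N''$ has order at most $p$. As $N''\subseteq N'$ and $[N:N']=p$, we
conclude that $N''=N'$.
\end{proof}

\section{Final step of the construction}

We now prove Proposition III. Write $S=\{v_1,\dots,v_s\}$. We shall
construct a $G$-extension of $\K$ together with $s$ further
$G$-extensions, the $i$-th of which agrees with it locally at $v_i$. The
compositum of these $s$ extensions absorbs all its ramification. Absorbing
ramification in a compositum is a classical idea (compare \cite{Fro62}).
Proposition \ref{prop2} ensures that the resulting unramified extension is
maximal.

Write $G=\varprojlim G_j$, where $G_0=1$ and each map $G_{j+1}\to G_j$ is
surjective with kernel of order $p$. The sequence is finite if $G$ is
finite. Let $\K=k_\infty$, or let $\K=k_n$ in the situation of Proposition
III (iii). By Proposition \ref{prop1} (d), the hypothesis on $\dim\bW$ in
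Proposition \ref{prop2} holds for every finite quotient $\Gamma$ of
$G^{s+1}$.

\begin{lem}\label{tower}
There is a compatible system of good homomorphisms
\[
\rho^{(j)}=(\rho_0^{(j)},\rho_1^{(j)},\dots,\rho_s^{(j)}):
\G\longrightarrow G_j^{s+1}
\]
such that $\rho_i^{(j)}=\rho_0^{(j)}$ on $D_{v_i}$ for $1\le i\le s$.
\end{lem}

\begin{proof}
Let $\rho^{(0)}$ be trivial, and suppose that $\rho^{(j)}$ is given. We
lift its components to $G_{j+1}$ one at a time, keeping the whole
$(s+1)$-tuple good.

Since $\G$ is free, $\rho_0^{(j)}$ has a lift to $G_{j+1}$. By Proposition
\ref{prop2} with $T=S$, some twist $\rho_0^{(j+1)}$ of this lift makes the
tuple good.

Now let $1\le i\le s$, and suppose that the components $0,\dots,i-1$ have
been lifted. Let $N$ be the kernel of the present tuple. Choose any lift
$\lambda:\G\to G_{j+1}$ of $\rho_i^{(j)}$. On $D_{v_i}$, the maps
$\lambda$ and $\rho_0^{(j+1)}$ lift the same homomorphism, so they differ
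by a character of $D_{v_i}$. By Proposition \ref{prop1} (b), this
character extends to $\G$. After twisting we may therefore assume that
$\lambda=\rho_0^{(j+1)}$ on $D_{v_i}$. Then $\lambda(N\cap I_{v_i})=1$,
because $\rho_0^{(j+1)}$ is trivial on $N$. By Proposition \ref{prop2}
with $T=S\setminus\{v_i\}$, there is $c\in C_T$ such that the choice
$\rho_i^{(j+1)}=c\lambda$ makes the tuple good. As $c_{v_i}=0$, we still
have $\rho_i^{(j+1)}=\rho_0^{(j+1)}$ on $D_{v_i}$.
\end{proof}

In the limit we obtain a surjection
$\rho=(\rho_0,\dots,\rho_s):\G\to G^{s+1}$. Let $E$ be the fixed field of
its kernel. It is the union of the fields cut out by the $\rho^{(j)}$, so
$L_p(E)=E$ by (G2). Let $F\subseteq E$ be the fixed field of the normal
subgroup
\[
H=G\times1\times\dots\times1 .
\]
Then $\Gal(F/\K)\simeq G^s$. The group $\rho(D_{v_i})$ lies in
$\{(g_0,\dots,g_s)\mid g_0=g_i\}$, so it and its conjugates meet $H$
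trivially. Hence the primes above $p$ split completely in $E/F$, and $E/F$
is unramified. Since $L_p(E)=E$, we conclude that
\[
L_p(F)=E,\qquad \tG_F(p)\simeq H\simeq G .
\]
This proves (i) and (iii) of Proposition III.

For (ii), let $G$ be finite and $\K=k_\infty$. Since
$\G=\bigcap_n\G_{k_n}$, the homomorphism $\rho$ extends to $\G_{k_{n_0}}$
for some $n_0$. For $n\ge n_0$, let $E_n/k_n$ be the $G^{s+1}$-extension
cut out by its restriction to $\G_{k_n}$. Then $E=E_nk_\infty$. By
compactness, for large $n$ the identity $\rho_i=\rho_0$ holds on the
decomposition group of $v_i$ in $\G_{k_n}$. So $E_n$ is unramified over
the fixed field $F_n$ of $H$. The primes above $p$ are infinitely ramified
in the $\Z_p$-extension $E/E_{n_0}$, hence totally ramified in $E/E_n$ for
large $n$. For such $n$ we have $L_p(E_n)\subseteq L_p(E)=E$, which forces
$L_p(E_n)=E_n$. Therefore $\tG_{F_n}(p)\simeq G$.

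Proposition III is now proved, and with it Theorems \ref{thm1},
\ref{thm2} and \ref{thm3}.
\hfill$\Box$

\end{document}
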